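\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fin}{\mathcal{F}in}
\newcommand{\vcyc}{\mathcal{V}cyc}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\rprod}{\textstyle\prod'}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\cofib}{cofiber}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
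\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{exs}[equation]{Examples}
\newtheorem{nota}[equation]{Notation}

\begin{document}

\title{Arbitrary coefficients and assembly maps in $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a group and $\fin$ the family of its finite subgroups. By work of Yu and of Corti\~nas and Tartaglia, the assembly map
\[
H_*^G(\cE(G,\fin),KH(A))\to KH_*(A[G])
\]
is rationally injective when $A$ is a Schatten ideal. We prove that it is rationally injective for every ring $A$, and that the same holds with $K$-theory in place of homotopy $K$-theory. In particular, the $K$-theoretic Novikov conjecture holds for all groups and all coefficient rings, and Yu's theorem extends to the ring of compact operators. If $\cE(G,\fin)$ has a finite dimensional model, we show that the assembly map is split injective integrally. The proof uses no traces. It combines a transfer to a space of paths with a probabilistic construction which cuts these paths into bounded pieces.
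\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group, $\cF$ a family of subgroups and $\cE(G,\cF)$ its classifying space. Let $A$ be a ring, and let $E$ be either nonconnective algebraic $K$-theory or homotopy $K$-theory $KH$. Davis and L\"uck \cite{dl} associate to these data an equivariant homology theory $H^G(-,E(A))$, with value $E(A[H])$ at $G/H$, and an \emph{assembly map}
\begin{equation}\label{intro:assem}
H_*^G(\cE(G,\cF),E(A))\to E_*(A[G]).
\end{equation}
The Farrell--Jones conjecture predicts that \eqref{intro:assem} is bijective for the family $\vcyc$ of virtually cyclic subgroups. The \emph{$K$-theoretic Novikov conjecture} is the weaker statement that it is rationally injective for $E=K$ and the trivial family.

Let $\cB$ be the ring of bounded operators in a separable Hilbert space, $\cK$ the ideal of compact operators, $\cL^p$ the Schatten ideal and $\cS=\bigcup_p\cL^p$. Yu \cite{yu} showed that \eqref{intro:assem} is rationally injective for every $G$ when $E=K$, $A=\cS$ and $\cF=\vcyc$. Corti\~nas and Tartaglia \cite{cota} gave another proof, and recast the result as the rational injectivity of \eqref{intro:assem} for $E=KH$, $A=\cL^p$ and the family $\fin$ of finite subgroups. Both proofs rest on the operator trace. Our main result removes the hypothesis on the coefficients.

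\begin{thm}\label{intro:main}
Let $G$ be a group, $A$ a ring, and $E=K$ or $KH$.
\begin{itemize}
\item[i)] The rational assembly map
\[
H_*^G(\cE(G,\fin),E(A))\otimes\Q\to E_*(A[G])\otimes\Q
\]
is injective.
\item[ii)] If $\cE(G,\fin)$ has a finite dimensional model, then the assembly map
\[
H^G(\cE(G,\fin),E(A))\to E(A[G])
\]
is a split injection of spectra.
\end{itemize}
\end{thm}

The theorem applies to every operator ideal, and so contains the main theorem of \cite{cota}. It also has the following consequences.

\begin{cor}\label{intro:yu}
Let $A=\cS$ or $\cK$. For every group $G$ the assembly map
\[
H_*^G(\cE(G,\vcyc),K(A))\to K_*(A[G])
\]
is rationally injective. It is split injective if $\cE(G,\fin)$ has a finite dimensional model.
\end{cor}

\begin{cor}\label{intro:novikov}
For every group $G$ and every ring $A$ the map
\[
H_*(BG,K(A))\otimes\Q\to K_*(A[G])\otimes\Q
\]
is injective. If $A$ is a regular unital ring, for example $\Z$, then the Farrell--Jones assembly map $H_*^G(\cE(G,\vcyc),K(A))\to K_*(A[G])$ is rationally injective.
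\end{cor}

For $A=\Z$, the first assertion of Corollary \ref{intro:novikov} was proved by B\"okstedt, Hsiang and Madsen \cite{bhm} for groups with finitely generated homology. The second was proved for connective $K$-theory by L\"uck, Reich, Rognes and Varisco \cite{lrrv}, assuming homological finiteness of centralizers and a weak form of the Leopoldt--Schneider conjecture. In \cite{cota2} the Novikov conjecture for $\Z$ is deduced from the rational isomorphism conjecture for $\cL^1$. The earlier results for general rings that we know of require geometric hypotheses on $G$, such as hyperbolicity \cite{blr}, finite asymptotic dimension \cite{bar,cg} or finite decomposition complexity \cite{rty,kas}. The Baum--Connes assembly map factors through $K_*(\cK[G])$, and a group for which it is not rationally injective has been announced in \cite{oaibc}. By Corollary \ref{intro:yu}, such a failure arises only upon completing $\cK[G]$.

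We do not prove surjectivity of \eqref{intro:assem}, nor integral injectivity for groups without a finite dimensional $\cE(G,\fin)$. We do prove bijectivity after an extension of coefficients. We construct a profinite $G$-space $\Omega$ such that the assembly map for $\fin$ is an equivalence with coefficients in $C(\Omega,\Z)\otimes A$, and such that each finite subgroup has a fixed set carrying an invariant probability measure. Theorem \ref{intro:main} follows from these two properties.

Several ideas in the proof come from elsewhere. Gaining control by a transfer followed by a flow is the method of Farrell and Jones \cite{fj} and of Bartels, L\"uck and Reich \cite{blr}. Mayer--Vietoris arguments for covers whose members contain only bounded pieces of orbits are developed by Guentner, Willett and Yu \cite{gwy}. Auxiliary compact $G$-spaces were used for the Novikov conjecture by Higson \cite{hig}, and Cantor actions with an invariant measure were used for volume estimates by Braun and Sauer \cite{bs}. Choosing centers by exponentially distributed shifts is a device of Miller, Peng and Xu \cite{mpx}. The idea of averaging a path in $G$ over time, and of making an estimate which outweighs the exponential number of paths, was suggested by the proofs of the Bass conjectures in \cite{oaibass,oail1}. Those papers estimate traces, and we use none of their results.

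The paper is arranged as follows. Section \ref{sec:control} introduces categories of controlled complexes and gives a criterion, Lemma \ref{lem:vanish}, for their assembly map to be an equivalence. In Section \ref{sec:label} we show that the vertices of a graph of bounded degree can be weighted so that no path has many nearly optimal centers (Proposition \ref{prop:label}). In Section \ref{sec:mark} we use this to define a slowly varying function on the space of paths which cuts each path into bounded pieces (Proposition \ref{prop:mark}). Section \ref{sec:transfer} constructs the transfer and proves the isomorphism theorem for $C(\Omega,\Z)$ (Theorem \ref{thm:omega}). Theorem \ref{intro:main} and its corollaries are proved in Section \ref{sec:main}.

\begin{nota}
Rings need not be unital. For a nonunital ring $A$, the spectra $E(A[H])$ and $H^G(X,E(A))$ are the fibers of the maps induced by the augmentation $\tilde A\to\Z$ of its unitization. For $KH$, and for $K$ when $A$ satisfies excision, this agrees with the other usual definitions. In particular, the assembly map for $A$ is a retract of that for $\tilde A$.

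We work in the $\infty$-category of small dg categories over $\Z$ up to Morita equivalence. A \emph{$G$-category} is an object of it with an action of $G$. A unital ring is a category with one object. If $T$ is a $G$-set, $\Z[T]$ is the $G$-category with object set $T$ whose only morphisms are the multiples of the identities. We write $\Prob(X)$ for the set of finitely supported probability measures on a set $X$, and $C(\Omega)$ for the ring of locally constant functions from a profinite space $\Omega$ to $\Z$.
\end{nota}

\section{Equivariant homology of controlled complexes}\label{sec:control}

\subsection{Localizing theories}
By a \emph{theory} we mean a functor $E$ from $G$-categories to spectra which preserves filtered colimits and is localizing. The latter means that a fully faithful functor and its Verdier quotient are sent to a fibration sequence. The functor $T\mapsto E(\Z[T])$ then sends disjoint unions to sums, and defines an equivariant homology theory $H^G(-,E)$.

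\begin{exs}\label{exs:theories}
Let $R$ be a unital ring. Nonconnective $K$-theory is localizing and preserves filtered colimits \cite{bgt}. Tensor products and crossed products by $G$ preserve Verdier sequences and filtered colimits. Hence $\cC\mapsto K((\cC\otimes R)\rtimes G)$ is a theory. So is its analogue for $KH$, being the realization of these theories for the simplicial ring $R[\Delta^\bullet]$. As $(\Z[T]\otimes R)\rtimes G$ is the $R$-linear transport groupoid of $T$, the resulting homology theories are those of \cite{dl}. If $E$ is a theory and $\Omega$ is a profinite $G$-space, then $E_\Omega=E(C(\Omega)\otimes-)$ is a theory. The fiber of a map of theories is a theory.
\end{exs}

Fix a theory $E$. Let $\Sigma$ be the $G$-set of nonempty finite subsets of $G$. Its stabilizers are finite and every finite subgroup fixes a point. Thus the simplicial $G$-set $\Sigma^{\bullet+1}$ is a model for $\cE(G,\fin)$. For a functor $\cX$ from $G$-sets to $G$-categories, put
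\[
\Wh(\cX)=\cofib\bigl(|E(\cX(\Sigma^{\bullet+1}))|\to E(\cX(pt))\bigr).
\]
If $\cD$ is a $G$-category, $\Wh(\cD)$ stands for $\Wh(\cD\otimes\Z[-])$. This is the cofiber of the assembly map of the theory $E(\cD\otimes-)$.

\begin{lem}\label{lem:section}
If $\cX(\Sigma\times T)\to\cX(T)$ has a section natural in $T$, then $\Wh(\cX)=0$.
\end{lem}
\begin{proof}
The spectrum $\Wh(\cX)$ is a retract of $\Wh(\cX(\Sigma\times-))$. The latter vanishes because $\Sigma\times\Sigma^{\bullet+1}\to\Sigma$ has an equivariant extra degeneracy.
\end{proof}

For a sequence of functors $\cX_n$ write $\rprod_n\cX_n=\colim_m\prod_{n\ge m}\cX_n$. Since $\Wh$ preserves filtered colimits, the projections induce a natural map
\begin{equation}\label{map:germ}
\pi_*\Wh(\rprod_n\cX_n)\to\prod_n\pi_*\Wh(\cX_n)\Big/\bigoplus_n\pi_*\Wh(\cX_n).
\end{equation}
If all the $\cX_n$ equal $\cX$, the diagonal $\pi_*\Wh(\cX)\to\pi_*\Wh(\rprod_n\cX)$ followed by \eqref{map:germ} is injective. In particular the diagonal is injective.

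\subsection{Controlled complexes}\label{subsec:control}
Fix a commutative unital ring $\Lambda$ with an action of $G$. Let $Z$ be a $G$-set with an invariant metric $d$, which may take the value $\infty$, and let $T$ be a $G$-set. We consider chain complexes of $\Lambda$-modules with a given decomposition $C=\bigoplus_bC_b$ into finitely many finitely generated projective modules. Each summand has a degree, a \emph{position} $z_b\in Z$ and a \emph{label} $t_b\in T$.

A graded map between such complexes is \emph{admissible} if its nonzero components join summands with the same label. Its \emph{propagation} is the largest distance between the positions of summands joined by a nonzero component. We call $C$ a \emph{complex over $Z$} if its differential is admissible. We say that $b'$ is \emph{below} $b$ if it is reached from $b$ by a possibly empty chain of nonzero components of the differential. The \emph{width} of $C$ is the largest value of $d(z_b,z_{b'})$ with $b'$ below $b$.

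Now let $I$ be a set with a filter, so that we may speak of almost all $\iota\in I$, and let $(Z_\iota,d_\iota)_{\iota\in I}$ be metric $G$-sets as above. Define a dg category $\cC(T)$ as follows.
\begin{itemize}
\item An object is the germ of a family of complexes $C_\iota$ over $Z_\iota$, with labels in $T$, whose widths are uniformly bounded.
\item A morphism of degree $k$ is the germ of a family of admissible maps of degree $k$ whose propagations are uniformly bounded.
\end{itemize}
No uniform bound is imposed on ranks or degrees. The category $\cC(T)$ is closed under shifts and cones, because a chain of components in a mapping cone uses the given map at most once. The group $G$ acts by translating positions and labels and twisting the module structures. Maps of $G$-sets act by relabeling.

A \emph{support condition} is a nonempty collection $\fA$ of germs of families of subsets $A_\iota\subset Z_\iota$ which is closed under passing to subsets, finite unions, translation by $G$, and taking $\lambda$-neighborhoods for constant $\lambda$. Let $\cC_\fA\subset\cC$ be the full subcategory of objects whose sets of positions form a member of $\fA$. A family $A$ of invariant subsets generates a support condition $\langle A\rangle$. We write $\fA\vee\fB$ for the collection of unions of a member of $\fA$ and a member of $\fB$.

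\begin{lem}\label{lem:mv}
The spectrum $\Wh(\cC_{\fA\vee\fB})$ is the homotopy pushout of
\[
\Wh(\cC_\fA)\leftarrow\Wh(\cC_{\fA\cap\fB})\to\Wh(\cC_\fB).
\]
\end{lem}
\begin{proof}
It is enough to show that $\cC_\fA(T)/\cC_{\fA\cap\fB}(T)\to\cC_{\fA\vee\fB}(T)/\cC_\fB(T)$ is an equivalence for each $T$. Let $f:C\to C'$ be a chain map with $C$ in $\cC_\fB$ and $C'$ in $\cC_\fA$. The summands of $C'$ below those hit by $f$ span a subcomplex through which $f$ factors. It lies in $\cC_{\fA\cap\fB}$, since propagation and width are bounded. By the calculus of fractions, this factorization property implies that the functor is fully faithful.

Next let $C$ have its positions in $A\cup B$, with $A\in\fA$ and $B\in\fB$. The summands below those positioned in $A$ span a subcomplex in $\cC_\fA$, and the quotient lies in $\cC_\fB$. The resulting sequence is split as a sequence of graded objects. So the functor is essentially surjective.
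\end{proof}

Let $V_q$ be the $G$-set of functions $u:G\to[0,1]$ with $|\supp u|\le q$ and $\max u\ge1/q$. We give it the supremum norm. A family of $G$-maps $\pi_\iota:Z_\iota\to V_q$ is \emph{contracting on $\fA$} if, for all $A\in\fA$ and $\lambda,\varepsilon>0$, the following holds for almost all $\iota$:
\[
z,z'\in A_\iota,\quad d_\iota(z,z')\le\lambda\quad\Longrightarrow\quad\|\pi_\iota(z)-\pi_\iota(z')\|<\varepsilon.
\]

\begin{lem}\label{lem:vanish}
If there is a family of $G$-maps $Z_\iota\to V_q$ which is contracting on $\fA$, with $q$ independent of $\iota$, then $\Wh(\cC_\fA)=0$.
\end{lem}
\begin{proof}
For $u\in V_q$ let $u_{(k)}$ be its $k$-th largest value, counted with multiplicity, with $u_{(q+1)}=0$. One of the gaps $u_{(k)}-u_{(k+1)}$, $1\le k\le q$, is at least $1/q^2$. Let $A^k_\iota\subset Z_\iota$ be the set where this is true of the $k$-th gap of $\pi_\iota$. Then $\fA=\bigvee_k(\fA\cap\langle A^k\rangle)$. By Lemma \ref{lem:mv} and induction, it is enough to prove that $\Wh(\cC_\fB)=0$ for every support condition $\fB\subset\fA\cap\langle A^k\rangle$.

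For $z\in Z_\iota$ and $u=\pi_\iota(z)$, put $p(z)=\{g\in\supp u:u(g)\ge u_{(k)}\}$. This is a $G$-map $p:Z_\iota\to\Sigma$. Let $B\in\fB$ and $\lambda>0$. For almost all $\iota$, the $k$-th gap is at least $1/(2q^2)$ on $B_\iota$, and therefore $p$ agrees on any two points of $B_\iota$ at distance at most $\lambda$. So replacing each label $t_b$ by $(p(z_b),t_b)$ keeps differentials and morphisms admissible. This defines a natural section of $\cC_\fB(\Sigma\times T)\to\cC_\fB(T)$, and Lemma \ref{lem:section} applies.
\end{proof}

\section{Weights on graphs of bounded degree}\label{sec:label}

Let $X$ be a graph whose degrees are at most $\Delta$, where $\Delta\ge2$, and let $d$ be its metric. A \emph{track} in $X$ is a continuous map $\gamma:\R\to\Prob(X)$ such that
\[
|s-t|<2,\quad y\in\supp\gamma(s),\quad y'\in\supp\gamma(t)\quad\Longrightarrow\quad d(y,y')\le1.
\]
A track stays in one component of $X$, and in formulas involving it $x$ ranges over the vertices of that component. For $\mu\in\Prob(X)$ put $d(x,\mu)=\sum_y\mu(y)d(x,y)$. Given an integer $w\ge1$, set
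\begin{equation}\label{eq:score}
F_x(\gamma,t)=\frac1w\int_t^{t+w}d(x,\gamma(s))\,ds,\qquad
f_x(\gamma)=\min_{0\le t\le w}F_x(\gamma,t).
\end{equation}
Let $\rho,\delta>0$. A \emph{weighting} is a function $\xi:X\to\delta\Z\cap[0,6w]$. We call it \emph{good} if, for every track $\gamma$, at most $\rho w$ vertices $x$ satisfy
\begin{equation}\label{eq:tie}
f_x(\gamma)-\xi_x\le\delta+\min_{x'}\bigl(f_{x'}(\gamma)-\xi_{x'}\bigr).
\end{equation}
For a fixed track this condition involves finitely many weights. So the good weightings form a closed set.

We need an invariant form of the Lov\'asz local lemma.

\begin{lem}\label{lem:lll}
Consider a family of independent random variables with finitely many values, and a family of events, each determined by a specified finite set of the variables. Suppose that each event has probability at most $p$ and shares variables with at most $D$ others, where $ep(D+1)<1$. Then the set of assignments avoiding all the events carries a probability measure which is invariant under all automorphisms of these data.
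\end{lem}
\begin{proof}
Treating the components of the dependency graph independently, we may assume that there are countably many events. Sample the variables and proceed in rounds. In each round, give each event a fresh uniform random priority in $[0,1]$. Resample the variables of those events which currently occur and whose priority exceeds that of all occurring events with which they share a variable.

The theorem of Moser and Tardos \cite{mt}, in the form for infinite families given in \cite[\S3]{ber}, says that for any such resampling process the expected number of times a given event is resampled is finite. So almost surely each variable eventually keeps its value. An event which occurs in a given round is resampled with probability at least $1/(D+1)$. Hence almost surely no event occurs in the limit. The law of the limit is invariant, since the procedure involves no choices.
\end{proof}

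\begin{prop}\label{prop:label}
Given $\Delta\ge2$ and $\rho>0$, there are $0<\delta<1$ and $w$ such that, for every graph $X$ with degrees at most $\Delta$, the set of good weightings carries a probability measure invariant under the automorphisms of $X$.
\end{prop}
\begin{proof}
Put $b=\log(2\Delta)$, $\beta=2b$ and $Q=50be^\beta$. Choose $\delta\le1/(10\beta)$ such that $1/\delta$ is an integer and
\begin{equation}\label{eq:delta}
\bigl(8e^{3\beta+1}Q\delta/\rho\bigr)^{\rho/2}\le e^{-50b}.
\end{equation}
The integer $w$ will be taken large in terms of $\Delta$, $\rho$ and $\delta$. Let the $\xi_x$ be independent, with $\mathbb P(\xi_x=a)=ce^{-\beta a}$ for $a\in\delta\Z\cap[0,6w]$. Summing the geometric series gives $\delta\le c\le e^\beta\delta$.

We first treat discrete paths. A \emph{walk} is a sequence of vertices $y=(y_0,\dots,y_{2w-1})$ with $d(y_k,y_{k+1})\le1$. Define $F_x(y,t)$ and $f_x=f_x(y)$ by applying \eqref{eq:score} to the step function $s\mapsto y_{\lfloor s\rfloor}$. We have
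\[
|f_x-d(x,y_0)|\le2w,\qquad \sum_xe^{-b\,d(x,y_0)}\le2.
\]
So there is a unique real number $\theta=\theta_y$ with
\[
\sum_xe^{-\beta(f_x-\theta)}=Qw.
\]
The term $x=y_0$ shows that $\theta\le3w$ for large $w$. Let $B_y$ be the event that at least one of the following holds.
\begin{itemize}
\item[a)] No vertex satisfies $f_x-\xi_x\le\theta$.
\item[b)] For some integer $k$ with $-6w\le k\delta\le\theta+1$, at least $\rho w/2$ vertices satisfy $(k-1)\delta\le f_x-\xi_x<(k+3)\delta$.
\end{itemize}

To estimate a), we may assume that all the numbers $u_x=f_x-\theta$ are positive, since otherwise a) is impossible. If $u_x\le6w-1$, then counting the values in $[u_x,u_x+1)$ gives $\mathbb P(\xi_x\ge u_x)\ge e^{-\beta}e^{-\beta u_x}$. Since $u_x\ge d(x,y_0)-5w$, the remaining vertices satisfy
\[
\sum_{u_x>6w-1}e^{-\beta u_x}\le e^{-b(6w-1)}\sum_xe^{-bu_x}\le2e^{-b(w-1)}\le2.
\]
Thus a) has probability at most $\exp(-e^{-\beta}(Qw-2))\le e^{1-50bw}$.

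To estimate b), fix $k$. The condition on $x$ allows at most four values of $\xi_x$, all greater than $f_x-\theta-2$. The expected number of vertices satisfying it is therefore at most $\lambda=4e^{3\beta}Q\delta w$. By independence, the probability that at least $j=\lceil\rho w/2\rceil$ do so is at most $\lambda^j/j!\le(e\lambda/j)^j$. By \eqref{eq:delta} this is at most $e^{-50bw}$. There are at most $10w/\delta$ values of $k$. Hence $\mathbb P(B_y)\le e^{-40bw}$ for large $w$.

The event $B_y$ involves only vertices with $f_x\le\theta+6w+2$, and these lie within distance $12w$ of $y_0$. A ball of radius $r$ has at most $e^{br}$ vertices, and at most $e^{2bw}$ walks start at a given vertex. So $B_y$ shares variables with at most $e^{26bw}$ of the other events, and Lemma \ref{lem:lll} applies.

It remains to prove that a weighting $\xi$ which avoids all the $B_y$ is good. Let $\gamma$ be a track for which more than $\rho w$ vertices satisfy \eqref{eq:tie}. For $0\le k<2w$ choose $y_k$ independently with law $\int_k^{k+1}\gamma(s)\,ds$. Then $y$ is a walk, and $|d(x,y_k)-d(x,\gamma(s))|\le1$ for $s\in[k,k+1]$. In particular
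\begin{equation}\label{eq:crude}
|f_x(y)-f_x(\gamma)|\le1\quad\text{for all }x.
\end{equation}
For fixed $x$, the variables $d(x,y_k)-\int_k^{k+1}d(x,\gamma(s))\,ds$ are independent, have mean zero, and are bounded by $1$. By Kolmogorov's maximal inequality, all their partial sums have absolute value at most $\delta w/4$, except with probability at most $32/(\delta^2w)\le1/2$. When this is so,
\[
|F_x(y,t)-F_x(\gamma,t)|\le\delta/2+2/w\le\delta\qquad(0\le t\le w),
\]
and hence $|f_x(y)-f_x(\gamma)|\le\delta$. By averaging, there is a walk $y$ for which the last inequality holds for at least $\rho w/2$ of the vertices satisfying \eqref{eq:tie}.

Let $m=\min_x(f_x(\gamma)-\xi_x)\ge-6w$. Since a) fails for $y$, \eqref{eq:crude} gives $m\le\theta_y+1$. The vertices just found have $f_x(y)-\xi_x\in[m-\delta,m+2\delta]$. So b) holds for $y$ with $k=\lfloor m/\delta\rfloor$, a contradiction.
\end{proof}

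\section{Cutting paths into bounded pieces}\label{sec:mark}

Let $S\subset G$ be a finite symmetric set containing $1$. Let $P=P_S\subset\Prob(G)$ be the simplicial complex whose simplices are the nonempty sets $\sigma$ with $\sigma^{-1}\sigma\subset S$. It is locally finite and cocompact, and $P\subset V_{|S|}$. Let $\Gamma$ be the space of maps $\gamma:\R\to P$ such that $\|\gamma(s)-\gamma(t)\|_1\le|s-t|$, with the topology of uniform convergence on compact sets. It is locally compact, and $G$ acts on it cocompactly. Put $\gamma^s(t)=\gamma(s+t)$.

Let $\Omega$ be a profinite $G$-space. We call a map on $\Omega\times\Gamma$ \emph{local} if it is continuous, is locally constant in $\omega$ for each $\gamma$, and depends on $\gamma$ only through its restriction to a fixed interval $[-m,m]$. We say that $\Omega$ is \emph{measured} if, for every finite subgroup $H$, the fixed set $\Omega^H$ carries a probability measure invariant under the normalizer $N_GH$.

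\begin{prop}\label{prop:mark}
For each $\epsilon>0$ there are a measured profinite $G$-space $\Omega_{S,\epsilon}$ and an integer $q_0$ with the following property. For every $N>0$ there are $L>0$ and an invariant local map $\phi:\Omega_{S,\epsilon}\times\Gamma\to[0,1]$ such that, for all $(\omega,\gamma)$, the function $\phi(s)=\phi(\omega,\gamma^s)$ satisfies:
\begin{itemize}
\item[i)] it is $\epsilon$-Lipschitz;
\item[ii)] it has a zero in every closed interval of length $L$;
\item[iii)] if $\phi<1$ on a closed interval $J$ of length at most $N$, then $\bigcup_{s\in J}\supp\gamma(s)$ has at most $q_0$ elements.
\end{itemize}
\end{prop}
\begin{proof}
Take $\delta$ and $w$ from Proposition \ref{prop:label}, for $\Delta=|S^2|+1$ and $\rho=\epsilon/16$. In the first two steps, $\gamma$ is a track in a graph with degrees at most $\Delta$, and $\xi$ is a good weighting. We omit $\gamma$ from the notation.

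\smallskip\noindent\emph{Step 1: active centers.}
Put
\[
\Phi(t)=\min_x\bigl(F_x(t)-\xi_x\bigr),\qquad
r_x(t)=F_x(t)-\xi_x-\min_{|s-t|\le w}\Phi(s).
\]
Then $-6w\le\Phi\le w$ and $r_x\ge0$. Fix a continuous function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\delta/2]$ and to $0$ on $[\delta,\infty)$, and define
\[
a_x(t)=\max_s\bigl(\chi(r_x(s))-2|s-t|/w\bigr)\in[0,1].
\]
Each $a_x$ is $(2/w)$-Lipschitz. We claim the following, with $D_0=28w^2/\delta$.
\begin{itemize}
\item[(A)] For each $t$, at most $\rho w$ vertices have $a_x(t)>0$. They lie within distance $10w$ of every point of $\supp\gamma(t)$.
\item[(B)] Every closed interval of length $D_0$ contains a $t$ with $a_x(t)=1$ for some $x$.
\end{itemize}
If $a_x(t)>0$, then $r_x(s)<\delta$ for some $s$ in $J=[t-w/2,t+w/2]$. Since $J\subset[s-w,s+w]$, we get $F_x(s)-\xi_x<\delta+\min_J\Phi$. So $x$ satisfies \eqref{eq:tie} for the track $\gamma^{t-w/2}$. Moreover $F_x(s)\le7w+1$, and during $[s,s+w]$ the track stays within $2w$ of each point of $\supp\gamma(t)$. This proves (A).

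For (B), start at the midpoint of the interval. As long as $\Phi(t)$ exceeds $\min_{|s-t|\le w}\Phi(s)$ by more than $\delta/2$, move to a point where this minimum is attained. The process stops after at most $14w/\delta$ moves. At the final time $t$, a vertex realizing $\Phi(t)$ has $a_x(t)=1$.

\smallskip\noindent\emph{Step 2: cuts.}
Fix a continuous function $\psi:[0,1]\to[0,1]$ equal to $0$ on $[0,1/4]$ and to $1$ on $[1/2,1]$. Put
\begin{gather*}
c_x(t)=\min\Bigl\{4a_x(t)-3,\ 1-4\min_{[t,t+N]}a_x\Bigr\},\qquad
\kappa_x(t)=t+\int_0^N\psi\Bigl(\min_{[t,t+s]}a_x\Bigr)ds,\\
\phi(s)=\max\Bigl\{0,\ \sup_{x,t}\bigl(c_x(t)-\epsilon|s-\kappa_x(t)|\bigr)\Bigr\}.
\end{gather*}
Clearly $\phi$ takes values in $[0,1]$ and satisfies i), and its construction commutes with time translation. The value $\phi(0)$ is continuous in $\gamma$. It depends only on the restriction of $\gamma$ to a bounded interval and on the weighted graph in a bounded neighborhood of $\gamma(0)$. Both bounds are independent of the graph, the weighting and the track.

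Suppose $c_x(t)>0$. Then $a_x$ falls below $1/4$ in $[t,t+N]$, so the integral defining $\kappa_x(t)$ may be extended to $\infty$. It follows that, among such $t$, the number $\kappa_x(t)$ depends only on the component of $\{a_x\ge1/2\}$ containing $t$. As $a_x(t)>3/4$, that component contains $[t-w/8,t+w/8]$.

Let $L=2(N+2/\epsilon+w)$ and let $J$ be an interval of length $L$. Each $s\in J$ with $\phi(s)>0$ is within $1/\epsilon$ of some $\kappa_x(t)$ with $c_x(t)>0$. The times $t$ which occur, together with their $(w/8)$-neighborhoods, lie in an interval $J'$ of length $3L/2$. By (A),
\[
\sum_x|\{t\in J':a_x(t)>0\}|\le\rho w\cdot3L/2.
\]
So at most $6\rho L$ pairs consisting of a vertex and a component occur. The set $\{s\in J:\phi(s)>0\}$ thus has measure at most $12\rho L/\epsilon<L$. This proves ii).

Now let $\phi<1$ on $J=[t_0,t_1]$, where $t_1-t_0\le N$. We claim that all vertices visited during $J$ lie within distance $D=D_0+20w+1$ of each point of $\supp\gamma(t_0)$. This is clear if $t_1-t_0\le D_0$. Otherwise (B) gives $t\in[t_0,t_0+D_0]$ and $x$ with $a_x(t)=1$. If $a_x(t')=0$ for some $t'\in[t,t_1]$, then $c_x(t)=1$ and $\kappa_x(t)\in[t,t']$. This would give $\phi(\kappa_x(t))=1$, which is excluded. So $a_x>0$ on $[t,t_1]$, and the claim follows from (A). Note that $D$ does not depend on $N$.

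\smallskip\noindent\emph{Step 3: the space $\Omega_{S,\epsilon}$.}
Let $X$ be the graph on $G$ in which $g$ is joined to $gs$ for $s\in S^2\setminus\{1\}$. Two probability measures at $\ell^1$-distance less than $2$ have intersecting supports. So every $\gamma\in\Gamma$ is a track in $X$, and projects to a track in $H\backslash X$ for every subgroup $H$.

Consider the pairs $\omega=(H,\xi)$, where $H$ is a finite subgroup and $\xi$ is a good weighting of $H\backslash X$. Regard them as points of the compact space
\[
\{0,1\}^G\times(\delta\Z\cap[0,6w])^G,
\]
on which $G$ acts by conjugating $H$ and translating $\xi$. Let $\Omega_{S,\epsilon}$ be the closure of the set of these pairs. The pair $(H,\xi)$ is fixed by $H$, and $N_GH$ acts on the graph $H\backslash X$. Hence $\Omega_{S,\epsilon}$ is measured, by Proposition \ref{prop:label}.

For $\omega=(H,\xi)$, let $\phi(\omega,\gamma)$ be the value $\phi(0)$ of Step 2 for the projected track. This is $G$-invariant and satisfies i) and ii). To check iii), translate so that $1\in\supp\gamma(t_0)$, and write $B_r=S^{2r}$. By Step 2, the elements visited during $J$ form a connected subset of $X$ contained in $HB_D$. If $hb$ and $h'b'$ are adjacent or equal, with $h,h'\in H$ and $b,b'\in B_D$, then $h^{-1}h'\in H\cap B_{2D+1}$. So the visited set lies in $H'B_D$, where $H'$ is the finite group generated by $H\cap B_{2D+1}$. The finite set $B_{2D+1}$ has finitely many subsets, so there are finitely many possibilities for $H'$. This gives a bound $q_0$ independent of $\omega$, $\gamma$ and $N$.

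Finally, when $\gamma$ ranges over a compact subset of $\Gamma$, $\phi(\omega,\gamma)$ depends on finitely many coordinates of $\omega$. Hence $\phi$ extends to a local map on $\Omega_{S,\epsilon}\times\Gamma$. Each instance of i)--iii) concerns a bounded interval of time, so these properties hold for the extension.
\end{proof}

\begin{cor}\label{cor:uv}
In the situation of Proposition \ref{prop:mark}, put $q=2q_0+|S|$. There are equivariant local maps $u:\Omega_{S,\epsilon}\times\Gamma\to V_q$ and $v:\Omega_{S,\epsilon}\times\Gamma\to P$ such that:
\begin{itemize}
\item[i)] if $\phi\le4/5$ between $0$ and $s$, then $\|u(\omega,\gamma^s)-u(\omega,\gamma)\|\le|s|/N$;
\item[ii)] if $\phi\ge1/5$ between $0$ and $s$, then $v(\omega,\gamma^s)=v(\omega,\gamma)$.
\end{itemize}
\end{cor}
\begin{proof}
Choose continuous functions $\psi_\pm:[0,1]\to[0,1]$ such that $\psi_-=1$ on $[0,4/5]$, $\psi_-(1)=0$, $\psi_+=1$ on $[1/5,1]$ and $\psi_+(0)=0$. Write $[s,t]$ for the interval between $s$ and $t$, in either order. For $g\in G$ put
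\[
u(\omega,\gamma)(g)=\max\Bigl\{\gamma(0)(g),\ \max_t\,(1-|t|/N)_+\,\psi_-\bigl(\max_{[0,t]}\phi\bigr)\,\gamma(t)(g)\Bigr\}.
\]
Part iii) of the proposition, applied on each side of $0$, shows that $u$ takes values in $V_q$. Under the hypothesis of i), the first entry of the maximum is redundant for both $\gamma$ and $\gamma^s$, and $\psi_-(\max_{[0,t]}\phi)=\psi_-(\max_{[s,t]}\phi)$ for all $t$. So passing from $\gamma$ to $\gamma^s$ only replaces $|t|$ by $|t-s|$. This proves i). Next put
\[
\tau(\omega,\gamma)=\int_0^L\psi_+\bigl(\min_{[0,t]}\phi\bigr)\,dt,\qquad v(\omega,\gamma)=\gamma(\tau(\omega,\gamma)).
\]
By part ii) of the proposition, the integral may be extended to $\infty$. Under the hypothesis of ii) we therefore have $\tau(\omega,\gamma^s)=\tau(\omega,\gamma)-s$, which proves ii).
\end{proof}

\section{The assembly map with $C(\Omega)$-coefficients}\label{sec:transfer}

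From now on $\Omega$ is the product of the spaces $\Omega_{S,1/(2n)}$, over all finite symmetric sets $S\ni1$ and all integers $n\ge10$, and $\Lambda=C(\Omega)$. Product measures show that $\Omega$ is measured.

Fix $S$. Let $I$ be the set of pairs $\iota=(n,i)$ of integers with $n\ge10$ and $i\ge1$. A statement holds for \emph{almost all} $\iota$ if, for all but finitely many $n$, it holds for all but finitely many $i$. Apply Proposition \ref{prop:mark} and Corollary \ref{cor:uv} with $\epsilon=1/(2n)$ and $N=2i$. We obtain an equivariant local map
\[
\Psi_\iota=(\phi,u,v):\Omega\times\Gamma\to Z_\iota=[0,1]\times V_{q(n)}\times P,
\]
where $q(n)$ does not depend on $i$. Call two points $(\phi,u,v)$ and $(\phi',u',v')$ of $Z_\iota$ \emph{neighbors} if
\begin{itemize}
\item $|\phi-\phi'|\le1/n$;
\item $\|u-u'\|\le1/i$ whenever $\min(\phi,\phi')\le7/10$;
\item $\|v-v'\|\le1/n$ whenever $\max(\phi,\phi')\ge3/10$.
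\end{itemize}
Let $d_\iota$ be the resulting graph metric. Since $\phi$ varies by at most $1/n\le1/10$ in time $2$, Corollary \ref{cor:uv} gives
\begin{equation}\label{eq:flow}
d_\iota\bigl(\Psi_\iota(\omega,\gamma),\Psi_\iota(\omega,\gamma^s)\bigr)\le1\qquad(|s|\le2).
\end{equation}

Let $\cC(T)$ be the category of Subsection \ref{subsec:control} for these data. Let $\cD(T)$ be the dg category of complexes over a single point with labels in $T$; it is a model for $\Lambda\otimes\Z[T]$. Forgetting positions gives a functor
\[
U:\cC\to\rprod_n\rprod_i\cD.
\]

Let $\cQ_S$ be the dg localization \cite{toen} of the linearized face poset of $P_S$ at all its arrows. Equivalently, it is the linearization of the fundamental $\infty$-groupoid of $P_S$. It has an equivariant augmentation $\cQ_S\to\Z$. The union of the $P_S$ is the full simplex on $G$, which is contractible. Therefore
\begin{equation}\label{eq:colim}
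\colim_S\cQ_S\simeq\Z.
\end{equation}

\begin{prop}\label{prop:transfer}
There is an equivariant functor $\mathrm{tr}:\cQ_S\otimes\Lambda\otimes\Z[T]\to\cC(T)$, natural in $T$, such that $U\circ\mathrm{tr}$ is naturally and equivariantly equivalent to the augmentation followed by the diagonal $\cD(T)\to\rprod_n\rprod_i\cD(T)$.
\end{prop}
\begin{proof}
Fix $\iota$ and write $\Psi=\Psi_\iota$. Choose an integer $m$ such that $\Psi$ depends only on $\omega$ and $\gamma|_{[-m,m]}$. By equivariance and cocompactness, the three components of $\Psi$ are uniformly continuous in this restriction, uniformly in $\omega$. So there is an integer $\ell$ such that, with $\eta=1/\ell$,
\begin{equation}\label{eq:close}
\sup_{|t|\le m}\|\gamma(t)-\gamma'(t)\|_1\le\eta\quad\Longrightarrow\quad d_\iota\bigl(\Psi(\omega,\gamma),\Psi(\omega,\gamma')\bigr)\le1.
\end{equation}

\smallskip\noindent\emph{Step 1: a polyhedron of paths.}
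Put $M=(2m+3)\ell$. Let $Y$ be the space of sequences $(p_0,\dots,p_M)$ in $P$ such that consecutive terms lie in a common simplex and have $\ell^1$-distance at most $\eta$. We regard $Y$ as a subspace of $\Gamma$, by putting $\gamma(-m-3+k\eta)=p_k$, interpolating linearly, and extending by constants. Prescribing a simplex for each consecutive pair defines a convex polytope. These polytopes and their faces form a locally finite, finite dimensional, cocompact $G$-complex with underlying space $Y$. For a closed simplex $\sigma$ of $P$, the set $Y_\sigma=\{p_0\in\sigma\}$ is a finite subcomplex.

Consider the following homotopy of $Y$, which we call a \emph{sweep}. For $k=M,M-1,\dots,1$ in turn, move the $k$-th term linearly from $p_k$ to $p_{k-1}$. While it moves, the adjacent terms are $p_{k-1}$ and, if $k<M$, $p_k$. So the sequence stays in $Y$. A sweep moves each term by at most $\eta$, and ends at $(p_0,p_0,p_1,\dots,p_{M-1})$. A succession of $M$ sweeps deforms $Y_\sigma$ onto the constant sequences in $\sigma$. Thus $Y_\sigma$ is contractible.

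Let $x$ be a vertex of $\sigma$. Define a homotopy $h:Y_\sigma\times[0,1]\to Y_\sigma$ in $2\ell$ stages. In stage $j$, perform a sweep, and then move the initial term linearly to
\[
\Bigl(1-\frac j{2\ell}\Bigr)p_0+\frac j{2\ell}\,x,
\]
where $p_0$ is the initial term of the original sequence. This last move has length at most $\eta$. The homotopy starts at the identity, ends in $Y_x$, and preserves $Y_x$. After $j$ stages, the path $\gamma$ has become one which agrees with $\gamma^{-j\eta}$ on $[-m-1,m]$. Hence each $h(\gamma,t)$ is within $\eta$, on $[-m,m]$, of $\gamma^{-s}$ for some $s\in[0,2]$. By \eqref{eq:flow} and \eqref{eq:close},
\begin{equation}\label{eq:track}
d_\iota\bigl(\Psi(\omega,\gamma),\Psi(\omega,h(\gamma,t))\bigr)\le2.
\end{equation}

\smallskip\noindent\emph{Step 2: chain complexes.}
Triangulate $Y$ by an iterated barycentric subdivision. Take it so fine that, on each simplex and for each $\omega$, the three components of $\Psi(\omega,-)$ vary by at most $1/(ni(1+\dim Y))$. Write $\hat c$ for the barycenter of a simplex $c$. Let $C_\iota(\sigma)$ be the oriented simplicial chain complex of $Y_\sigma$ with coefficients in $\Lambda$. Decompose the copy of $\Lambda$ belonging to $c$ as
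\[
\Lambda=\bigoplus_zC\bigl(\{\omega:\Psi(\omega,\hat c)=z\}\bigr),
\]
and give the summand indexed by $z$ the position $z$. The sum is finite because $\Psi$ is local.

A $\Lambda$-linear map can have a nonzero component between two such summands only if the corresponding clopen sets meet. A chain of nonzero components of the differential has at most $\dim Y$ steps. So $C_\iota(\sigma)$ has width at most $1$. Giving all summands the label $t\in T$, we obtain an object $C(\sigma,t)$ of $\cC(T)$. Inclusions of faces and multiplication by elements of $\Lambda$ define chain maps of propagation zero. This gives a dg functor on the tensor product of the linearized face poset with $\Lambda\otimes\Z[T]$. It is natural in $T$. It is equivariant, by the canonical isomorphisms $g\,C(\sigma,t)\cong C(g\sigma,gt)$.

\smallskip\noindent\emph{Step 3: face inclusions become equivalences.}
By the two-out-of-three property, it suffices to treat the inclusion of a vertex $x\in\sigma$. Subdivide the cell complex $Y_\sigma\times[0,1]$ and take a simplicial approximation $h'$ of $h$. It maps $Y_x\times[0,1]$ and $Y_\sigma\times\{1\}$ into $Y_x$. On $Y_\sigma\times\{0\}$ it approximates the identity, so there $h'_\#$ composed with the subdivision operator is the identity chain map. Sending $c$ to the image under $h'$ of the subdivided prism $c\times[0,1]$ therefore gives, up to sign, a contraction of $C_\iota(\sigma)/C_\iota(x)$.

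Each simplex $c'$ occurring in the image of $c$ is a face of a simplex which meets $h(c\times[0,1])$. By \eqref{eq:track} and the choice of triangulation, $\Psi(\omega,\hat c)$ and $\Psi(\omega,\hat c')$ are at distance at most $4$, for every $\omega$. So the contraction has propagation at most $4$, independently of $\iota$. Thus $C(x,t)\to C(\sigma,t)$ is a homotopy equivalence in $\cC(T)$. By the universal property of the localization, the functor of Step 2 induces the required functor $\mathrm{tr}$.

Finally, the augmentations $C_\iota(\sigma)\to\Lambda$ are equivariant and natural in $\sigma$. They are homotopy equivalences once positions are forgotten, because the $Y_\sigma$ are contractible. This identifies $U\circ\mathrm{tr}$.
\end{proof}

\begin{thm}\label{thm:omega}
For every theory $E$, the assembly map
\[
H^G(\cE(G,\fin),E_\Omega)\to H^G(pt,E_\Omega)
\]
is an equivalence.
\end{thm}
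\begin{proof}
We must prove that $\Wh(\Lambda)=0$. By \eqref{eq:colim}, it suffices to show that
\begin{equation}\label{map:aug}
\pi_*\Wh(\cQ_S\otimes\Lambda)\to\pi_*\Wh(\Lambda)
\end{equation}
is zero for each $S$. Let $\fA^-=\langle\{\phi\le1/2\}\rangle$ and $\fA^+=\langle\{\phi\ge1/2\}\rangle$, so that $\cC=\cC_{\fA^-\vee\fA^+}$.

Consider points of $Z_\iota$ within distance $\lambda$ of $\{\phi\ge1/2\}$, and suppose $n\ge10\lambda$. A chain of at most $\lambda$ steps between neighbors, starting at such a point, stays in $\{\phi\ge3/10\}$. Hence it changes $v$ by at most $\lambda/n$. So the projection $v:Z_\iota\to P\subset V_{|S|}$ is contracting on $\fA^+$. By Lemma \ref{lem:vanish}, $\Wh$ vanishes on $\cC_{\fA^+}$ and on $\cC_{\fA^-\cap\fA^+}$. By Lemma \ref{lem:mv}, the map
\begin{equation}\label{map:minus}
\Wh(\cC_{\fA^-})\to\Wh(\cC)
\end{equation}
is an equivalence.

For fixed $n$, let $\cV_n$ be the category of Subsection \ref{subsec:control} for the index set $\N$ with the cofinite filter, where the $i$-th space is $V_{q(n)}$ with the metric $i\|u-u'\|$. The identity maps are contracting, so $\Wh(\cV_n)=0$ by Lemma \ref{lem:vanish}. For $n\ge10\lambda$, a chain of at most $\lambda$ steps starting within distance $\lambda$ of $\{\phi\le1/2\}$ stays in $\{\phi\le7/10\}$. Hence it changes $u$ by at most $\lambda/i$. Keeping only the coordinate $u$ of each position therefore factors the restriction of $U$ as
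\[
\cC_{\fA^-}\to\rprod_n\cV_n\to\rprod_n\rprod_i\cD.
\]
By \eqref{map:minus} and the naturality of \eqref{map:germ}, the composite
\[
\pi_*\Wh(\cC)\xrightarrow{\ U\ }\pi_*\Wh(\rprod_n\rprod_i\cD)\to
\prod_n\pi_*\Wh(\rprod_i\cD)\Big/\bigoplus_n\pi_*\Wh(\rprod_i\cD)
\]
is zero. By Proposition \ref{prop:transfer}, precomposing it with the transfer gives \eqref{map:aug} followed by a diagonal map. That diagonal map is injective, by the remark after \eqref{map:germ}. Hence \eqref{map:aug} is zero.
\end{proof}

\section{The assembly map with arbitrary coefficients}\label{sec:main}

In this section we abbreviate $H^G(\cE(G,\fin),E)$ to $H^G(E)$.

Let $R$ be a unital ring and let $E$ be the theory given by $K$ or $KH$ with coefficients in $R$, as in Examples \ref{exs:theories}. For a profinite $G$-space $\Omega'$ put $M_{\Omega'}(T)=E_{\Omega'}(\Z[T])\otimes\R$. Let $H\subset G$ be finite and put $W_H=N_GH/H$. Up to the factor $\R$, the spectrum $M_{\Omega'}(G/H)$ is $K$ or $KH$ of $(C(\Omega')\otimes R)\rtimes H$.

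Tensoring with permutation modules makes $M_{\Omega'}(G/H)$ a module over the rationalized $K$-theory spectrum of finite $H$-sets. That ring spectrum is discrete, and equals the rational Burnside ring of $H$. The module structure is natural in $\Omega'$ and compatible with the action of $W_H$. Let $e_H$ be the idempotent of the rational Burnside ring whose mark is $1$ at $H$ and $0$ at the proper subgroups. It is fixed by $W_H$. So $e_HM_{\Omega'}(G/H)$ is a direct summand of $M_{\Omega'}(G/H)$ as a spectrum with $W_H$-action, naturally in $\Omega'$.

The next lemma is a form of the usual rational splitting of proper homology theories; compare \cite{lchern}.

\begin{lem}\label{lem:split}
The natural map
\[
\bigoplus_{(H)}\bigl(e_HM_{\Omega'}(G/H)\bigr)_{hW_H}\to H^G(E_{\Omega'})\otimes\R
\]
is an equivalence. The sum runs over the conjugacy classes of finite subgroups.
\end{lem}
\begin{proof}
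Write $M=M_{\Omega'}$. Filter the source by the order of $H$, and the target by the families of subgroups of order at most $k$. The $k$-th subquotient of the target is the sum, over the classes with $|H|=k$, of $(C_H)_{hW_H}$. Here $C_H$ is the cofiber of
\[
H^G(G\times_H\cE_H,M)\to M(G/H),
\]
and $\cE_H$ is the classifying space of the family of proper subgroups of $H$. So it suffices to show that $e_HM(G/H)\to C_H$ is an equivalence.

The Burnside ring acts on the homology theory $X\mapsto H^G(G\times_HX,M)$ of $H$-spaces. The idempotent $e_H$ acts as zero on the value at $H/H'$ for each proper subgroup $H'$, and hence on the value at $\cE_H$. On the other hand, $1-e_H$ is a rational combination of classes $[H/H']$ with $H'$ proper. Multiplication by $[H/H']$ factors through the theory $X\mapsto H^G(G\times_H(H/H'\times X),M)$, which sends $\cE_H\to pt$ to an equivalence. So $1-e_H$ acts as zero on $C_H$, and the claim follows.
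\end{proof}

\begin{prop}\label{prop:measure}
The map $H^G(E)\to H^G(E_\Omega)$ is rationally injective.
\end{prop}
\begin{proof}
Let $H$ be finite, and write $M=M_{pt}$. Restriction of functions is an $N_GH$-equivariant homomorphism $C(\Omega)\to C(\Omega^H)$, and $H$ acts trivially on its target. The ring $C(\Omega^H)$ is a filtered colimit of finite products of copies of $\Z$, and $K$ and $KH$ preserve finite products and filtered colimits. Restriction thus induces a $W_H$-equivariant map
\[
M_\Omega(G/H)\to C(\Omega^H)\otimes M(G/H).
\]
Integration against an invariant probability measure on $\Omega^H$ maps the target equivariantly to $M(G/H)$. The composite is left inverse to $M(G/H)\to M_\Omega(G/H)$. Hence $e_HM(G/H)\to e_HM_\Omega(G/H)$ has a $W_H$-equivariant left inverse too. By Lemma \ref{lem:split}, $H^G(E)\otimes\R\to H^G(E_\Omega)\otimes\R$ is split injective.
\end{proof}

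\begin{proof}[Proof of Theorem \ref{intro:main}]
Since the assembly map for $A$ is a retract of that for $\tilde A$, we may assume that $A$ is unital. Let $E$ denote the corresponding theory. In the commutative square
\[
\begin{array}{ccc}
H^G(E)&\longrightarrow&H^G(pt,E)\\
\big\downarrow&&\big\downarrow\\
H^G(E_\Omega)&\longrightarrow&H^G(pt,E_\Omega)
\end{array}
\]
the left map is rationally injective by Proposition \ref{prop:measure}, and the bottom map is an equivalence by Theorem \ref{thm:omega}. This proves i).

For ii), put $E^0=E$ and let $E^{k+1}$ be the fiber of $E^k\to(E^k)_\Omega$. Let $C^k$ be the cofiber of the assembly map of $E^k$. Theorem \ref{thm:omega}, applied to $E^k$, shows that $C^{k+1}\to C^k$ is an equivalence.

If $H$ is finite, there is a point $\omega\in\Omega^H$. Evaluating at $g\omega$ on the object $gH$ gives an equivariant retraction $\Lambda\otimes\Z[G/H]\to\Z[G/H]$. Hence $E^{k+1}(\Z[G/H])\to E^k(\Z[G/H])$ is null.

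Now filter the spectra $H^G(E^k)$ by the skeleta of an $n$-dimensional model of $\cE(G,\fin)$. The maps $H^G(E^{k+1})\to H^G(E^k)$ are null on the subquotients. So the restriction of such a map to filtration $j$ factors through filtration $j-1$, and $H^G(E^{n+1})\to H^G(E)$ is null. The connecting map from $C^0\simeq C^{n+1}$ to the suspension of $H^G(E)$ factors through the suspension of this null map. It is therefore null, and the assembly map is split injective.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:yu}]
We argue as in \cite[\S4]{cota}. Both $\cS$ and $\cK$ are equal to their squares and stable under tensoring with $\cL^1$. So they are sub-harmonic in the sense of \cite[Def.~6.5.1]{ct}. For such an ideal $A$ and every group $H$, the map $K(A[H])\to KH(A[H])$ is an equivalence \cite[Thm.~8.2.5, Rmk.~8.2.6]{ct}. Thus the assembly maps for $K(A)$ and $KH(A)$ agree. For $KH$, the map $\cE(G,\fin)\to\cE(G,\vcyc)$ induces an equivalence in equivariant homology \cite[Thm.~7.4]{bl}. Now apply Theorem \ref{intro:main}.
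\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:novikov}]
We may again assume that $A$ is unital. Take $\Omega'=pt$ in Lemma \ref{lem:split}. The summand of the trivial subgroup is $(BG_+\wedge K(A))\otimes\R$, so the first assertion follows from Theorem \ref{intro:main}. If $A$ is regular, the map
\[
H^G_*(\cE(G,\fin),K(A))\to H^G_*(\cE(G,\vcyc),K(A))
\]
is a rational isomorphism \cite[Thm.~0.3]{ls}. This gives the second assertion.
\end{proof}

\end{document}
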